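\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\dbb}{\bar{\partial}_{b}}
\newcommand{\Hs}{\mathrm{H}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\Cinf}{\mathrm{C}^{\infty}}
\newcommand{\cO}{\overline{\Omega}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{#1.~Step:} \emph{#2}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jump}{jump}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ang}{\langle}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
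\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Cauchy--Riemann complex on Lipschitz domains]{Regular decompositions for $\db$ and closed range of $\dbb$ on Lipschitz pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy--Riemann complex on a bounded pseudoconvex domain $\Omega\subseteq\C^{n}$ whose boundary is only Lipschitz. We construct one linear operator $R$, bounded on $\Hs^{s}(\Omega)$ for every real $s$, such that $f=\db Rf+R\db f$ for all $(0,q)$-forms with $q\geq1$. Hence $\db u=f$ can be solved without loss in every Sobolev space and in $\Cinf(\cO)$, which extends Kohn's theorem from smooth to Lipschitz boundaries. From this decomposition we deduce that the tangential operator $\dbb$, whose weak and strong definitions agree, has closed range in $\Lp^{2}(\partial\Omega)$. This removes the plurisubharmonic defining function from a theorem of Shaw. We also obtain closed range of $\db$ in $\Lp^{2}$ on annuli with an arbitrary Lipschitz pseudoconvex hole.
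\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\C^{n}$, $n\geq2$, be a bounded pseudoconvex domain with strongly Lipschitz boundary. We are concerned with the Cauchy--Riemann equation and its tangential counterpart,
\[
  \db u=f\quad\text{in }\Omega
  \qquad\text{and}\qquad
  \dbb g=f\quad\text{on }\partial\Omega .
\]
By H\"ormander's theorem \cite{Ho65} the first equation is solvable in $\Lp^{2}(\Omega)$ for every closed $f$, whatever the boundary looks like. For smooth boundaries much more is true. Kohn \cite{Ko73} solved it in every Sobolev space $\Hs^{s}(\Omega)$, $s\geq0$, and in $\Cinf(\cO)$. Shaw \cite{Sh85}, Boas and Shaw \cite{BoSh86} and Kohn \cite{Ko86} showed that $\dbb$ has closed range in $\Lp^{2}(\partial\Omega)$. Both statements make sense on a Lipschitz domain, but their proofs differentiate the normal vector. This leads to the question:
\begin{center}
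  \textit{``Do these theorems remain true for Lipschitz boundaries?''}
\end{center}

The answers known to us restrict either the Sobolev index or the domain. On a general Lipschitz pseudoconvex domain, the results of Berndtsson and Charpentier \cite{BeCh00} and Harrington \cite{Ha08} give solvability in $\Hs^{s}(\Omega)$ for small $s>0$, depending on $\Omega$. For $\mathrm{C}^{1}$ boundaries Harrington \cite{Ha09} reached all $s<\frac12$. If there is a Lipschitz plurisubharmonic defining function, then $s=\frac12$ is due to Michel and Shaw \cite{MiSh01}, and the closed range of $\dbb$ is due to Shaw \cite{Sh03}. Smooth solutions exist on domains with suitable Stein neighborhoods \cite{Du79} and on transversal intersections of smooth pseudoconvex domains \cite{MiSh99}. The index $s=1$ governs the $\Lp^{2}$ theory on annuli with hole $\Omega$. It was obtained for products and for certain intersections in \cite{CLS18}, see also \cite{ChHa21,FLS17}.

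We answer the question affirmatively, without any of these restrictions. In the following two main theorems a form of degree $q$ is a $(0,q)$-form, and $\mathrm{d}z=\mathrm{d}z_{1}\wedge\dots\wedge\mathrm{d}z_{n}$.

\begin{theorem}\label{th:main-interior}
Let $\Omega\subseteq\C^{n}$ be a bounded pseudoconvex Lipschitz domain. There is a linear operator $R$ on the forms of degree $q\geq1$ with coefficients in $\bigcup_{s\in\R}\Hs^{s}(\Omega)$ that lowers the degree by one, is bounded on $\Hs^{s}(\Omega)$ for every $s\in\R$, and satisfies
\begin{equation}\label{eq:decomposition}
  f=R\db f+\db Rf .
\end{equation}
In particular, if $\db f=0$ and $f$ is in $\Hs^{s}(\Omega)$ or in $\Cinf(\cO)$, then $u=Rf$ solves $\db u=f$ in the same space.
\end{theorem}

\begin{theorem}\label{th:main-boundary}
Let $\Omega\subseteq\C^{n}$ be a bounded pseudoconvex Lipschitz domain and $1\leq q\leq n-1$. A tangential form $f\in\Lp^{2}(\partial\Omega)$ of degree $q$ can be written as $f=\dbb g$ with $g\in\Lp^{2}(\partial\Omega)$ if and only if
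\begin{equation}\label{eq:compatibility}
  \int_{\partial\Omega}f\wedge\phi\wedge\mathrm{d}z=0
  \quad\text{for all closed }\phi\in\Cinf(\cO)\text{ of degree }n-q-1 .
\end{equation}
For $q\leq n-2$ this condition is equivalent to $\dbb f=0$. In particular, $\dbb$ has closed range in every degree.
\end{theorem}

Here $\dbb$ may be defined weakly, by duality, or strongly, by limits of smooth forms. Both definitions give the same operator, see Theorem~\ref{th:weak-strong}. The consequence for annuli is Theorem~\ref{th:annulus}.

The operator $R$ does not depend on $s$. This appears to be new even for smooth boundaries: Kohn's weighted solution operator is chosen according to $s$, and the canonical operator is irregular on worm domains \cite{Ba92,Ch96}. Some assumption on the boundary is necessary, because solvability in $\Cinf(\cO)$ fails on the Hartogs triangle \cite{ChCh91}.

Our strategy has parallels with the work of Skrepek and Pauly \cite{SkPa23} on $\Lp^{2}$ tangential traces for $\operatorname{curl}$. They use a regular decomposition to pass from a field to a potential whose boundary values can be controlled. They approximate in each Lipschitz chart by a construction along one fixed direction, so that the normal is never differentiated. An adjoint argument then yields the result for the complementary boundary condition. Theorem~\ref{th:weak-strong} carries their weak equals strong question over to $\dbb$.

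For $\operatorname{curl}$ the regular decomposition can be quoted from \cite{PaSc22}. For $\db$ its role is played by \eqref{eq:decomposition}, and proving it is the main part of this article. We split a form into dyadic pieces by convolutions that only look into a fixed interior cone of each chart. These commute with $\db$ exactly. We solve for each piece in $\Lp^{2}$ and reassemble the solutions with convolutions of the same kind. The only errors come from the partition of unity, and a weight $e^{-t\abs{z}^{2}}$ makes them small. The convolutions are Rychkov's \cite{Ry99}, which Shi and Yao \cite{ShYa} have used for integral formulas on strictly pseudoconvex domains. Absorbing commutators by a weight is Kohn's idea \cite{Ko73}. The passage to the boundary by a jump formula follows \cite{Sh85,Sh03}.

\section{Preliminary}

Throughout, $n\geq2$ and $\Omega\subseteq\C^{n}=\R^{2n}$ is a bounded Lipschitz domain. This means that near every boundary point, in suitable orthonormal coordinates, $\Omega$ is the region below the graph of a Lipschitz function. Pseudoconvexity is assumed only where we say so. We write $\Sigma=\partial\Omega$, $\sigma$ for the surface measure and $\nu$ for the outer normal.

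Function spaces of forms are understood coefficientwise, with the $\mathrm{d}\bar z^{J}$ orthonormal. \emph{Closed} means $\db$-closed, and forms of degree $-1$ or $n+1$ are zero. All results carry over to $(p,q)$-forms componentwise.

The space $\Hs^{s}(\Omega)$ consists of the restrictions of $\Hs^{s}(\C^{n})$ and carries the quotient norm. The smooth restrictions form the space $\Cinf(\cO)=\bigcap_{s}\Hs^{s}(\Omega)$. We also set
\[
  \Hs^{s}_{\cO}=\{w\in\Hs^{s}(\C^{n}) : \supp w\subseteq\cO\}.
\]
Forms $w$ and $\phi$ of degrees $q$ and $n-q$ are paired by $\ang{w,\phi}=\int w\wedge\phi\wedge\mathrm{d}z$. Since $\Omega$ is Lipschitz, this pairing identifies $\Hs^{s}_{\cO}$ with the dual of $\Hs^{-s}(\Omega)$ for every $s\in\R$, see \cite[Ch.~3]{Mc00}. For $w$ of degree $q$ we have $\ang{\db w,\phi}=(-1)^{q+1}\ang{w,\db\phi}$.

Pseudoconvexity enters only through the following result.

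\begin{theorem}[H\"ormander \cite{Ho65}]\label{th:hormander}
Let $U\subseteq\C^{n}$ be bounded, open and pseudoconvex, let $t>0$ and $\norm{f}_{t}^{2}=\int_{U}\abs{f}^{2}e^{-t\abs{z}^{2}}$. For every closed $f\in\Lp^{2}(U)$ of degree $q\geq1$ there is a $u\in\Lp^{2}(U)$ with $\db u=f$ and $\norm{u}_{t}\leq c_{0}t^{-1/2}\norm{f}_{t}$, where $c_{0}$ is an absolute constant.
\end{theorem}

From now on $\norm{\cdot}_{t}$ refers to $U=\Omega$. Let $\Omega$ be pseudoconvex and let $\Pi$ be the $\norm{\cdot}_{t}$-orthogonal projection onto the closed forms. For $g\in\Lp^{2}(\Omega)$ of positive degree let $K_{t}g$ be the solution of $\db u=\Pi g$ with least norm. If also $\db g\in\Lp^{2}(\Omega)$, then $K_{t}\db g=g-\Pi g$. Hence $K_{t}$ is linear and
\begin{equation}\label{eq:K}
  \norm{K_{t}g}_{t}\leq c_{0}t^{-1/2}\norm{g}_{t},
  \qquad
  \db K_{t}g=g-K_{t}\db g\quad\text{if }\db g\in\Lp^{2}(\Omega).
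\end{equation}

Let $\vartheta$ be the formal adjoint of $\db$ on $\C^{n}$, so that $\db\vartheta+\vartheta\db=-\frac14\Delta$. Let $\mathcal{N}$ be the convolution with the Newtonian fundamental solution of $-\frac14\Delta$, and let $G=\vartheta\mathcal{N}$ be the Bochner--Martinelli--Koppelman operator. For compactly supported $w$ we have
\begin{equation}\label{eq:G}
  \db Gw+G\db w=w,\qquad \vartheta Gw=0 .
\end{equation}
Moreover, $Gw$ is harmonic outside $\supp w$, and $G$ maps $\Hs^{s}_{\mathrm{comp}}$ continuously into $\Hs^{s+1}_{\mathrm{loc}}$.

Fix an open ball $B\supseteq\cO$ and put $\Omega^{+}=\Omega$ and $\Omega^{-}=B\setminus\cO$. We need two classical facts from potential theory on Lipschitz domains.

\begin{theorem}[see {\cite[Sec.~5]{JeKe95}} and \cite{CMM82,Ve84}]\label{th:potential}
\leavevmode
\begin{enumerate}
\item[(i)] If $v\in\Hs^{1/2}(\Omega^{\pm})$ is harmonic, then $v$ has a nontangential limit $\gamma_{\pm}v$ almost everywhere on $\Sigma$. Its nontangential maximal function, for truncated cones of any fixed aperture, has $\Lp^{2}(\Sigma)$ norm at most $C\norm{v}_{\Hs^{1/2}(\Omega^{\pm})}$.
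\item[(ii)] The map $h\mapsto\nabla\mathcal{N}(h\sigma)$ is bounded from $\Lp^{2}(\Sigma)$ to $\Hs^{1/2}(\Omega^{\pm})$.
\end{enumerate}
\end{theorem}

Finally, we fix the charts. Cover $\cO$ by finitely many Lipschitz charts and one interior set, and take a subordinate partition of unity. This gives real functions $\chi_{1},\dots,\chi_{J}\in\Cinf_{c}(\C^{n})$ with $\sum_{j}\chi_{j}^{2}=1$ near $\cO$, unit vectors $e_{j}$, and numbers $r,\kappa\in(0,1)$ with the following property. Let
\[
  \Gamma_{j}=\{y\in\R^{2n} : y\cdot e_{j}\geq\kappa\abs{y}\}.
\]
If $\dist(x,\supp\chi_{j})\leq r$, $y\in\Gamma_{j}$ and $0<\abs{y}\leq r$, then
\begin{equation}\label{eq:cone}
  x\in\cO\ \Rightarrow\ x+y\in\Omega,
  \qquad
  x\notin\Omega\ \Rightarrow\ x-y\notin\cO .
\end{equation}

\begin{remark}\label{re:locality}
Let $\mu\in\Cinf_{c}(\C^{n})$ be supported in $\{y\in-\Gamma_{j}:\abs{y}\leq r\}$, and let $w$ be a distribution on $\C^{n}$ that vanishes in $\Omega$. By \eqref{eq:cone} we have $(\mu*w)(x)=0$ for all $x\in\Omega$ with $\dist(x,\supp\chi_{j})\leq r$. If in addition $\supp w\subseteq\supp\chi_{j}$, then $\mu*w$ vanishes in all of $\Omega$.
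\end{remark}

\section{Regular decomposition for $\Hs^{s}(\Omega)$}

\subsection{One-sided dyadic pieces}

By \cite[Thm.~4.1]{Ry99} there is a Schwartz function $\Phi_{j}$, supported in $-\Gamma_{j}$, with integral $1$ and with all moments of positive order equal to $0$. Choose $\zeta\in\Cinf_{c}(\{\abs{y}<1\})$ with $\zeta=1$ near $0$ and put
\[
  \varphi_{j,k}(y)=\zeta(y)\,2^{2nk}\Phi_{j}(2^{k}y)\quad(k\geq0),
  \qquad\varphi_{j,-1}=0 .
\]
For $k\geq0$ write $a=\varphi_{j,k}$ and $b=\varphi_{j,k-1}$, and define
\[
  \alpha_{j,k}=a-b,
  \qquad
  \beta_{j,k}=3(a+b)-2(a*a+a*b+b*b).
\]
These kernels are smooth and supported in $\{y\in-\Gamma_{j}:\abs{y}\leq2\}$. We write $\ang{\xi}=(1+\abs{\xi}^{2})^{1/2}$.

\begin{lemma}\label{le:kernels}
For every $N\in\R$ there is a constant $C_{N}$ such that
\begin{equation}\label{eq:symbol}
  \abs{\hat\alpha_{j,k}(\xi)}+\abs{\hat\beta_{j,k}(\xi)}\leq C_{N}\bigl(2^{-k}\ang{\xi}\bigr)^{N}
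  \quad\text{for all }j,k,\xi .
\end{equation}
As $l\to\infty$, both $\hat\varphi_{j,l}$ and $\sum_{k=0}^{l}\hat\alpha_{j,k}\hat\beta_{j,k}$ converge to $1$ pointwise and boundedly.
\end{lemma}

\begin{proof}
Let $\lambda=2^{-k}\ang{\xi}$ and $N\geq0$. The function $\zeta-1$ vanishes near $0$ and $\Phi_{j}$ is Schwartz. Therefore
\[
  \abs{\hat\varphi_{j,k}(\xi)-\hat\Phi_{j}(2^{-k}\xi)}\leq C_{N}2^{-kN}\ang{\xi}^{-N}\leq C_{N}\min(\lambda^{N},\lambda^{-N}).
\]
Moreover, $\hat\Phi_{j}$ decays rapidly and $1-\hat\Phi_{j}$ vanishes to infinite order at $0$. Hence
\[
  \abs{\hat\varphi_{j,k}(\xi)}\leq C_{N}\lambda^{-N}
  \quad\text{and}\quad
  \abs{1-\hat\varphi_{j,k}(\xi)}\leq C_{N}\lambda^{N}.
\]
Now $\hat\alpha_{j,k}$ and $\hat\beta_{j,k}$ are polynomials in the bounded quantities $(\hat a,\hat b)$, and these polynomials vanish at $(0,0)$ and at $(1,1)$. The first zero gives \eqref{eq:symbol} for $N\leq0$. The second gives it for $N>0$ and $k\geq1$. For $N>0$ and $k=0$ it is trivial, as $\lambda\geq1$.

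With $p(x)=3x^{2}-2x^{3}$ we have $\hat\alpha_{j,k}\hat\beta_{j,k}=p(\hat a)-p(\hat b)$. So the sum in the statement equals $p(\hat\varphi_{j,l})$, which tends to $p(1)=1$.
\end{proof}

Let $t\geq2/r$. For a kernel $\mu$ we write $\mu^{t}(y)=t^{2n}\mu(ty)$. Remark~\ref{re:locality} then applies to $\varphi^{t}_{j,k}$, $\alpha^{t}_{j,k}$ and $\beta^{t}_{j,k}$. The length scale $1/t$ is the one on which the weight $e^{-t\abs{z}^{2}}$ is essentially constant.

\begin{definition}
Let $\ell^{s}_{t}$ be the space of families $g=(g_{j,k})_{1\leq j\leq J,\,k\geq0}$ of forms in $\Lp^{2}(\Omega)$ with
\[
  \norm{g}_{\ell^{s}_{t}}^{2}=\sum_{j,k}4^{ks}\norm{g_{j,k}}_{t}^{2}<\infty .
\]
For $f\in\Hs^{s}(\Omega)$ with an extension $\tilde f\in\Hs^{s}(\C^{n})$, and for $g\in\ell^{s}_{t}$, we define on $\Omega$
\begin{align*}
  (\cA f)_{j,k}&=\alpha^{t}_{j,k}*(\chi_{j}\tilde f),
  &\cB g&=\sum_{j,k}\chi_{j}\,(\beta^{t}_{j,k}*g^{0}_{j,k}),\\
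  (\cA' f)_{j,k}&=\alpha^{t}_{j,k}*(\db\chi_{j}\wedge\tilde f),
  &\cB' g&=\sum_{j,k}\db\chi_{j}\wedge(\beta^{t}_{j,k}*g^{0}_{j,k}).
\end{align*}
The superscript $0$ denotes the extension by zero.
\end{definition}

By Remark~\ref{re:locality}, $\cA f$ and $\cA'f$ do not depend on the choice of $\tilde f$. For the same reason any other extension of $g_{j,k}$ gives the same terms in $\cB g$ and $\cB'g$. Every entry of $\cA f$ is in $\Cinf(\cO)$.

\begin{lemma}\label{le:reproducing}
For fixed $t$ the operators $\cA,\cA'\colon\Hs^{s}(\Omega)\to\ell^{s}_{t}$ and $\cB,\cB'\colon\ell^{s}_{t}\to\Hs^{s}(\Omega)$ are bounded, locally uniformly in $s\in\R$, and $\cB\cA=\mathrm{I}$. Moreover,
\begin{equation}\label{eq:commute}
  \db\cA f=\cA\db f+\cA'f,
  \qquad
  \db\cB g=\cB\db g+\cB'g .
\end{equation}
Here $\db$ acts on families entrywise, and the second identity holds whenever $g$ and $\db g$ belong to some $\ell^{s}_{t}$.
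\end{lemma}

\begin{proof}
Put $\lambda_{k}=2^{-k}\ang{\xi/t}$. Using \eqref{eq:symbol} with large positive and large negative $N$ we get
\[
  \sum_{k}\lambda_{k}^{-2s}\abs{\hat\alpha_{j,k}(\xi/t)}^{2}
  +\sum_{k}\lambda_{k}^{2s}\abs{\hat\beta_{j,k}(\xi/t)}^{2}\leq C,
\]
locally uniformly in $s$. For fixed $t$, Plancherel's theorem and the Cauchy--Schwarz inequality therefore give, on $\C^{n}$,
\[
  \sum_{k}4^{ks}\norm{\alpha^{t}_{j,k}*h}_{\Lp^{2}}^{2}\leq C\norm{h}_{\Hs^{s}}^{2},
  \qquad
  \norm[\Big]{\sum_{k}\beta^{t}_{j,k}*h_{k}}_{\Hs^{s}}^{2}\leq C\sum_{k}4^{ks}\norm{h_{k}}_{\Lp^{2}}^{2}.
\]
This proves the boundedness and the convergence of the series in $\Hs^{s}(\Omega)$.

To compute $\cB\cA f$ we may extend $(\cA f)_{j,k}$ by $\alpha^{t}_{j,k}*(\chi_{j}\tilde f)$. Lemma~\ref{le:kernels} then gives $\cB\cA f=\sum_{j}\chi_{j}^{2}f=f$.

The first identity in \eqref{eq:commute} is the product rule. So is the second, because $\db(g_{j,k}^{0})-(\db g_{j,k})^{0}$ vanishes in $\Omega$ and does not contribute by Remark~\ref{re:locality}.
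\end{proof}

Consequently,
\[
  \norm{f}_{s,t}\coloneqq\norm{\cA f}_{\ell^{s}_{t}}
\]
is an equivalent norm on $\Hs^{s}(\Omega)$. The equivalence constants depend on $t$, but are locally uniform in $s$. The point of the next lemma is that its constants do not depend on $t$.

\begin{lemma}\label{le:uniform}
For every $m>0$ there is a constant $C$ such that $\cA\cB$, $\cA\cB'$ and $\cA'\cB$ have norm at most $C$ on $\ell^{s}_{t}$ for all $\abs{s}\leq m$ and all $t\geq2/r$.
\end{lemma}

\begin{proof}
Coefficientwise, the matrix entries of these operators are finite sums of maps $g\mapsto(Sg^{0})\vert_{\Omega}$ with
\[
  Sh=\alpha^{t}_{i,l}*\bigl(\chi\,(\beta^{t}_{j,k}*h)\bigr),
\]
where $\chi$ belongs to a fixed finite subset of $\Cinf_{c}(\C^{n})$. All constants below are independent of $t$, $k$ and $l$.

\step{1}{Estimate without weight.}
For $N\in\mathbb{Z}$ equip $\Hs^{N}(\C^{n})$ with the norm $\norm{\ang{\xi/t}^{N}\hat h}_{\Lp^{2}}$. Multiplication by $\chi$ is bounded for this norm, uniformly in $t\geq1$. This follows from the Leibniz rule if $N\geq0$ and by duality if $N<0$. By \eqref{eq:symbol}, convolution with $\beta^{t}_{j,k}$ maps $\Lp^{2}$ to $\Hs^{N}$ with norm at most $C_{N}2^{kN}$. Likewise, convolution with $\alpha^{t}_{i,l}$ maps $\Hs^{N}$ to $\Lp^{2}$ with norm at most $C_{N}2^{-lN}$. Since $N$ may have either sign, we obtain
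\[
  \norm{S}_{\Lp^{2}\to\Lp^{2}}\leq C_{N}2^{-N\abs{k-l}}
  \quad\text{for all }N\in\mathbb{N}.
\]

\step{2}{Insert the weight.}
Tile $\C^{n}$ by cubes $Q$ of side $1/t$, and let $Q^{*}$ be the $4/t$-neighborhood of $Q$. The sets $Q^{*}$ have bounded overlap, and $Sh=S(\one_{Q^{*}}h)$ on $Q$. Let $Q$ meet $\Omega$ and let $z,z'\in Q^{*}$. Since $\Omega$ is bounded,
\[
  \abs[\big]{t\abs{z}^{2}-t\abs{z'}^{2}}\leq t\abs{z-z'}\,(\abs{z}+\abs{z'})\leq C .
\]
So on $Q^{*}$ the weight is comparable to a constant $\omega_{Q}$. Summing over the cubes that meet $\Omega$ gives
\[
  \norm{Sg^{0}}_{t}^{2}
  \leq C\norm{S}_{\Lp^{2}\to\Lp^{2}}^{2}\sum_{Q}\omega_{Q}\norm{g^{0}}_{\Lp^{2}(Q^{*})}^{2}
  \leq C_{N}4^{-N\abs{k-l}}\norm{g}_{t}^{2}.
\]

\step{3}{Sum the entries.}
Take $N\geq m+1$. Then $2^{ls}\norm{Sg^{0}}_{t}\leq C2^{-\abs{k-l}}2^{ks}\norm{g}_{t}$ for $\abs{s}\leq m$. Young's inequality for sequences completes the proof.
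\end{proof}

\subsection{The decomposition}

In this subsection $\Omega$ is pseudoconvex. We let $K_{t}$ act entrywise on families. On forms of positive degree we define
\[
  T_{t}=\cB K_{t}\cA,
  \qquad
  E_{t}=\cB'K_{t}\cA-\cB K_{t}\cA' .
\]
By Lemma~\ref{le:reproducing} and \eqref{eq:K}, both operators are bounded on $\Hs^{s}(\Omega)$ for \emph{every} $s\in\R$. The operator $T_{t}$ lowers the degree by one, and $E_{t}$ preserves it.

\begin{lemma}\label{le:parametrix}
For every $f\in\bigcup_{s}\Hs^{s}(\Omega)$ of positive degree we have
\[
  \db T_{t}f+T_{t}\db f=f+E_{t}f
  \quad\text{and}\quad
  \db E_{t}f=E_{t}\db f .
\]
For every $m>0$ there is a constant $C$, independent of $t$, such that
\[
  \norm{E_{t}f}_{s,t}\leq Ct^{-1/2}\norm{f}_{s,t}
  \quad\text{for }\abs{s}\leq m .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:K} and \eqref{eq:commute} we have
\[
  \db K_{t}\cA f=\cA f-K_{t}\cA\db f-K_{t}\cA'f .
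\]
If $f\in\Hs^{s}(\Omega)$, then all terms belong to $\ell^{s-1}_{t}$. Thus the second identity in \eqref{eq:commute} applies to $g=K_{t}\cA f$ and gives
\[
  \db T_{t}f=\cB\cA f-T_{t}\db f-\cB K_{t}\cA'f+\cB'K_{t}\cA f=f-T_{t}\db f+E_{t}f .
\]
Consequently, $\db(\mathrm{I}+E_{t})f=\db T_{t}\db f=(\mathrm{I}+E_{t})\db f$.

For the estimate we insert $f=\cB\cA f$ and obtain
\[
  \cA E_{t}f=\bigl((\cA\cB')K_{t}-(\cA\cB)K_{t}(\cA'\cB)\bigr)\cA f .
\]
The operator $K_{t}$ has norm at most $c_{0}t^{-1/2}$ on $\ell^{s}_{t}$. The other factors are controlled by Lemma~\ref{le:uniform}.
\end{proof}

On a bounded range of $s$ we could now invert $\mathrm{I}+E_{t}$ by a Neumann series. To treat all $s$ at once, we stop each such series after finitely many terms and hand the remainder to a larger value of $t$.

\begin{proof}[Proof of Theorem~\ref{th:main-interior}]
We write $\norm{\cdot}_{(s)}$ for the operator norm on $\Hs^{s}(\Omega)$ with its usual norm.

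\step{1}{Choose the weights.}
For each integer $i\geq1$, Lemma~\ref{le:parametrix} provides a $t_{i}$ such that $\norm{E_{t_{i}}f}_{s,t_{i}}\leq\frac12\norm{f}_{s,t_{i}}$ for $\abs{s}\leq i$. By the equivalence of norms there is an $M_{i}\geq1$ with
\[
  \norm{T_{t_{i}}}_{(s)}\leq M_{i}
  \quad\text{and}\quad
  \norm{E_{t_{i}}^{l}}_{(s)}\leq M_{i}2^{-l}
  \quad\text{for }\abs{s}\leq i,\ l\geq0 .
\]

\step{2}{Truncate.}
Choose $N_{i}\geq1$ with $M_{i}2^{-N_{i}}\leq2^{-i}M_{i+1}^{-2}$ and put
\[
  R_{i}=T_{t_{i}}\sum_{l=0}^{N_{i}-1}(-E_{t_{i}})^{l},
  \qquad
  P_{i}=(-E_{t_{i}})^{N_{i}} .
\]
These are finite sums and products, so they are bounded on every $\Hs^{s}(\Omega)$. By Lemma~\ref{le:parametrix}, $P_{i}$ commutes with $\db$ and
\begin{equation}\label{eq:block}
  \db R_{i}+R_{i}\db=\mathrm{I}-P_{i}
\end{equation}
in positive degrees. For $\abs{s}\leq i$ we have
\[
  \norm{R_{i}}_{(s)}\leq2M_{i}^{2}
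  \quad\text{and}\quad
  \norm{P_{i}}_{(s)}\leq2^{-i}M_{i+1}^{-2}\leq\tfrac12 .
\]

\step{3}{Sum.}
Let $Q_{0}=\mathrm{I}$ and $Q_{i}=P_{i}\cdots P_{1}$, and define
\[
  R=\sum_{i=1}^{\infty}R_{i}Q_{i-1}.
\]
Fix $s\in\R$ and an integer $i_{0}\geq\max(\abs{s},1)$. The operator $Q_{i_{0}-1}$ is bounded on $\Hs^{s}(\Omega)$, and every further factor $P_{i}$ has norm at most $\frac12$. Hence $\norm{Q_{i}}_{(s)}\to0$. For $i>i_{0}$ we get
\[
  \norm{R_{i}Q_{i-1}}_{(s)}
  \leq\norm{R_{i}}_{(s)}\norm{P_{i-1}}_{(s)}\norm{Q_{i-2}}_{(s)}
  \leq2^{2-i}\sup_{l}\norm{Q_{l}}_{(s)} .
\]
So the series converges in operator norm on every $\Hs^{s}(\Omega)$. By \eqref{eq:block},
\[
  \db R_{i}Q_{i-1}f+R_{i}Q_{i-1}\db f=Q_{i-1}f-Q_{i}f .
\]
For $f\in\Hs^{s}(\Omega)$ we sum over $i$ in $\Hs^{s-1}(\Omega)$ and obtain \eqref{eq:decomposition}. Finally, $R$ preserves $\Cinf(\cO)=\bigcap_{s}\Hs^{s}(\Omega)$.
\end{proof}

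Applying \eqref{eq:decomposition} to $\db\phi$ shows that
\begin{equation}\label{eq:projection}
  \phi-R\db\phi\quad\text{is closed for $\phi$ of any degree $q\geq0$.}
\end{equation}
This gives a density result. For $s=q=0$ it says that the holomorphic functions in $\Cinf(\cO)$ are dense in the Bergman space, which for smooth boundaries is a theorem of Catlin \cite{Ca80}.

\begin{corollary}\label{co:density}
Let $\Omega$ be pseudoconvex, $s\in\R$ and $q\geq0$. The closed forms of degree $q$ in $\Cinf(\cO)$ are dense in the closed forms of degree $q$ in $\Hs^{s}(\Omega)$.
\end{corollary}

\begin{proof}
Let $f\in\Hs^{s}(\Omega)$ be closed and let $\tilde f\in\Hs^{s}(\C^{n})$ be an extension. Fix $t\geq2/r$ and put $f_{l}=\sum_{j}\chi_{j}^{2}\,(\varphi^{t}_{j,l}*\tilde f)\in\Cinf(\cO)$. By Lemma~\ref{le:kernels}, $f_{l}\to f$ in $\Hs^{s}(\Omega)$. As $\db\tilde f$ vanishes in $\Omega$, Remark~\ref{re:locality} gives
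\[
  \db f_{l}=\sum_{j}\db(\chi_{j}^{2})\wedge(\varphi^{t}_{j,l}*\tilde f)
  \to\db\Bigl(\sum_{j}\chi_{j}^{2}\Bigr)\wedge f=0
  \quad\text{in }\Hs^{s}(\Omega).
\]
Hence the smooth closed forms $f_{l}-R\db f_{l}$ converge to $f$.
\end{proof}

\subsection{The adjoint problem}

Theorem~\ref{th:main-interior} imposes no boundary condition. Its adjoint solves $\db$ with the complementary condition that the solution is supported in $\cO$.

\begin{theorem}\label{th:support}
Let $\Omega$ be pseudoconvex, $s\in\R$, and let $w\in\Hs^{s}_{\cO}$ have degree $q$ with $1\leq q\leq n$. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a distribution form $v$ with $\supp v\subseteq\cO$ and $\db v=w$ in $\C^{n}$.
\item[(b)] $\ang{w,\phi}=0$ for all closed $\phi\in\Cinf(\cO)$ of degree $n-q$.
\item[(c)] There is a $v\in\Hs^{s}_{\cO}$ with $\db v=w$ in $\C^{n}$.
\end{enumerate}
These conditions imply $\db w=0$, and for $q\leq n-1$ they are equivalent to it.
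\end{theorem}

\begin{proof}
The implication from (c) to (a) is trivial. A distribution supported in $\cO$ has finite order, so it lies in some $\Hs^{s'}_{\cO}$. Thus (a) gives $\ang{w,\phi}=\pm\ang{v,\db\phi}=0$, which is (b).

Assume (b). Since $R$ is bounded on $\Hs^{-s}(\Omega)$, the formula
\[
  \ang{v,\psi}=(-1)^{q}\ang{w,R\psi},
  \qquad\psi\in\Hs^{-s}(\Omega)\text{ of degree }n-q+1,
\]
defines a form $v\in\Hs^{s}_{\cO}$ of degree $q-1$. Let $\phi\in\Cinf_{c}(\C^{n})$ have degree $n-q$. On $\Omega$ the form $\phi-R\db\phi$ is closed by \eqref{eq:projection}, and it belongs to $\Cinf(\cO)$. Therefore
\[
  \ang{\db v,\phi}=(-1)^{q}\ang{v,\db\phi}=\ang{w,R\db\phi}=\ang{w,\phi},
\]
which is (c).

Clearly (a) implies $\db w=0$. Conversely, let $q\leq n-1$ and $\db w=0$. Every $\phi$ as in (b) has positive degree, so $\phi=\db R\phi$ with $R\phi\in\Cinf(\cO)$. Hence $\ang{w,\phi}=\pm\ang{\db w,R\phi}=0$.
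\end{proof}

\section{The boundary case}

\subsection{Weak and strong tangential derivatives}

This subsection does not use pseudoconvexity. Let $\theta$ be the $(0,1)$-part of the unit conormal, so that $\db\one_{\Omega}=-\theta\sigma$. At almost every point of $\Sigma$ let $\pi_{\tau}$ be the orthogonal projection onto the complement of the kernel of $a\mapsto\theta\wedge a$. The \emph{tangential forms} are the elements of
\[
  \Lp^{2}_{\tau}(\Sigma)=\{g\in\Lp^{2}(\Sigma):\pi_{\tau}g=g\}.
\]
They vanish in degree $n$. To a form $g\in\Lp^{2}(\Sigma)$ we associate the measure-valued form
\[
  [g]=(\theta\wedge g)\,\sigma ,
\]
whose degree is higher by one. We have $[g]=[\pi_{\tau}g]$, and $g\mapsto[g]$ is injective on $\Lp^{2}_{\tau}(\Sigma)$. For smooth $u$ the divergence theorem gives
\begin{equation}\label{eq:gauss}
  \db(\one_{\Omega}u)=\one_{\Omega}\db u-[u],
  \qquad
  \db(\one_{\C^{n}\setminus\Omega}u)=\one_{\C^{n}\setminus\Omega}\db u+[u].
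\end{equation}
Applying $\db$ to the first identity yields $\db[u]=-[\db u]$. Pairing it with $\phi$ yields $\ang{[u],\phi}=\int_{\Sigma}u\wedge\phi\wedge\mathrm{d}z$, and this formula extends by density to $u\in\Lp^{2}(\Sigma)$.

\begin{definition}
Let $g,f\in\Lp^{2}_{\tau}(\Sigma)$.
\begin{itemize}
\item We say $\dbb g=f$ \emph{weakly} if $\db[g]=-[f]$ as distributions on $\C^{n}$.
\item We say $\dbb g=f$ \emph{strongly} if there are $u_{k}\in\Cinf_{c}(\C^{n})$ with $\pi_{\tau}u_{k}\to g$ and $\pi_{\tau}\db u_{k}\to f$ in $\Lp^{2}(\Sigma)$.
\end{itemize}
\end{definition}

The strong relation implies the weak one. For the converse, Friedrichs' lemma on $\Sigma$ is not available, because $\theta$ is merely bounded. We work with potentials on both sides of $\Sigma$ instead.

\begin{definition}
Let $u$ be a form with harmonic coefficients on $\C^{n}\setminus\Sigma$, and let $Du$ denote $\db u$ computed on this open set. We call $u$ \emph{admissible} if $u$ and $Du$ belong to $\Hs^{1/2}(\Omega^{+})$ and to $\Hs^{1/2}(\Omega^{-})$. In this case we regard $u$ and $Du$ as elements of $\Lp^{2}_{\mathrm{loc}}(\C^{n})$ and put
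\[
  \jump u=\pi_{\tau}(\gamma_{-}u-\gamma_{+}u)\in\Lp^{2}_{\tau}(\Sigma).
\]
\end{definition}

If $u$ is admissible, then so is $Du$, because $DDu=0$.

\begin{lemma}\label{le:jump}
Let $u$ be admissible. Then $\db u=Du+[\jump u]$ in $\C^{n}$, and $\dbb\jump u=\jump Du$ strongly.
\end{lemma}

\begin{proof}
For $0<\epsilon<r$ put
\[
  u^{\pm}_{\epsilon}(x)=\sum_{j}\chi_{j}(x)^{2}\,u(x\pm\epsilon e_{j}).
\]
By \eqref{eq:cone}, $u^{+}_{\epsilon}$ is smooth near $\cO$ and $u^{-}_{\epsilon}$ is smooth near $\C^{n}\setminus\Omega$. On these sets
\[
  \db u^{\pm}_{\epsilon}=\sum_{j}\chi_{j}^{2}\,(Du)(\cdot\pm\epsilon e_{j})+\sum_{j}\db(\chi_{j}^{2})\wedge u(\cdot\pm\epsilon e_{j}).
\]
Recall that $\sum_{j}\chi_{j}^{2}=1$ and $\sum_{j}\db(\chi_{j}^{2})=0$ near $\cO$. Continuity of translations therefore gives $u^{\pm}_{\epsilon}\to u$ and $\db u^{\pm}_{\epsilon}\to Du$ in $\Lp^{2}$ on the respective side of $\Sigma$, in a fixed neighborhood of $\Sigma$.

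For $x\in\Sigma\cap\supp\chi_{j}$ the points $x\pm\epsilon e_{j}$ approach $x$ nontangentially, again by \eqref{eq:cone}. Theorem~\ref{th:potential}(i) and dominated convergence give
\[
  u^{\pm}_{\epsilon}\to\gamma_{\pm}u
  \quad\text{and}\quad
  \db u^{\pm}_{\epsilon}\to\gamma_{\pm}Du
  \quad\text{in }\Lp^{2}(\Sigma).
\]
Apply the two identities \eqref{eq:gauss} to $u^{+}_{\epsilon}$ and $u^{-}_{\epsilon}$, respectively, add them and let $\epsilon\to0$. This proves the first claim near $\Sigma$, and elsewhere it is trivial. For the second claim multiply $u^{-}_{\epsilon}-u^{+}_{\epsilon}$ by a cutoff function that equals $1$ near $\Sigma$ and is supported where both terms are smooth.
\end{proof}

\begin{lemma}\label{le:layer}
Let $\dbb g=f$ weakly. Then $G[g]$ is admissible, with $DG[g]=G[f]$ and $\jump G[g]=g$.
\end{lemma}

\begin{proof}
The forms $G[g]$ and $G[f]$ are locally integrable on $\C^{n}$ and harmonic off $\Sigma$. They belong to $\Hs^{1/2}(\Omega^{\pm})$ by Theorem~\ref{th:potential}(ii). By \eqref{eq:G},
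\[
  \db G[g]=[g]-G\db[g]=[g]+G[f].
\]
Hence $DG[g]=G[f]$, and $G[g]$ is admissible. Comparing with Lemma~\ref{le:jump} gives $[\jump G[g]]=[g]$.
\end{proof}

\begin{theorem}\label{th:weak-strong}
On the boundary of a bounded Lipschitz domain, $\dbb g=f$ holds weakly if and only if it holds strongly.
\end{theorem}

\begin{proof}
Let $\dbb g=f$ weakly. Then $\db[f]=-\db\db[g]=0$, that is, $\dbb f=0$ weakly. By Lemma~\ref{le:layer} the admissible form $u=G[g]$ satisfies $\jump u=g$ and $\jump Du=\jump G[f]=f$. Now apply Lemma~\ref{le:jump}.
\end{proof}

\subsection{Closed range}

To solve $\dbb g=f$ we write $f$ as the jump of a closed form and look for an admissible potential of that form. Inside $\Omega$ the potential comes from Theorem~\ref{th:main-interior}, and outside from Theorem~\ref{th:support}. Both are needed exactly at the index $\frac12$.

\begin{proof}[Proof of Theorem~\ref{th:main-boundary}]
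The form $[f]$ has degree $q+1$ and is supported in $\cO$. Condition \eqref{eq:compatibility} is condition (b) of Theorem~\ref{th:support} for $[f]$. Hence it implies $\dbb f=0$, and it is equivalent to $\dbb f=0$ if $q\leq n-2$. If $f=\dbb g$, then $[f]=-\db[g]$, so \eqref{eq:compatibility} is necessary. It also defines a closed subspace of $\Lp^{2}_{\tau}(\Sigma)$. It remains to show that it is sufficient.

Assume \eqref{eq:compatibility} and put $F=G[f]$. By Lemma~\ref{le:layer} and \eqref{eq:G}, $F$ is admissible and
\[
  \db F=[f],\qquad DF=0,\qquad\vartheta F=0,\qquad\jump F=f .
\]

\step{1}{The inner potential.}
The restriction $F\vert_{\Omega}\in\Hs^{1/2}(\Omega)$ is closed and has degree $q\geq1$. By Theorem~\ref{th:main-interior}, $R(F\vert_{\Omega})$ belongs to $\Hs^{1/2}(\Omega)$ and its $\db$ equals $F$. Extend it to a compactly supported $h\in\Hs^{1/2}(\C^{n})$ and put
\[
  u^{+}=(G\db h)\vert_{\Omega}\in\Hs^{1/2}(\Omega).
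\]
By \eqref{eq:G} we have $\db u^{+}=\db h=F$ and $\vartheta u^{+}=0$ in $\Omega$. Hence $-\frac14\Delta u^{+}=\vartheta F=0$ in $\Omega$.

\step{2}{The outer potential.}
Since $F\in\Hs^{1/2}(\Omega^{-})$ and $F$ is smooth outside $\cO$, there is an $\tilde F\in\Hs^{1/2}_{\mathrm{loc}}(\C^{n})$ that equals $F$ on $\C^{n}\setminus\cO$. The difference $Y_{0}=\tilde F-F$ lies in $\Lp^{2}(\C^{n})$ and is supported in $\cO$. Thus
\[
  w\coloneqq\db\tilde F=[f]+\db Y_{0}
\]
belongs to $\Hs^{-1/2}_{\cO}$. Both summands satisfy condition (b) of Theorem~\ref{th:support}, the first by \eqref{eq:compatibility} and the second because it satisfies (a). So there is a $v\in\Hs^{-1/2}_{\cO}$ with $\db v=w$. Then $Y=Y_{0}-v\in\Hs^{-1/2}_{\cO}$ solves $\db Y=-[f]$.

The form $GY\in\Hs^{1/2}_{\mathrm{loc}}(\C^{n})$ is harmonic outside $\cO$, and by \eqref{eq:G}
\[
  \db GY=Y-G\db Y=Y+F .
\]
Hence the restriction $u^{-}$ of $GY$ to $\C^{n}\setminus\cO$ is harmonic, lies in $\Hs^{1/2}(\Omega^{-})$ and satisfies $\db u^{-}=F$.

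\step{3}{Take the jump.}
Let $u$ be equal to $u^{+}$ in $\Omega$ and to $u^{-}$ outside $\cO$. Then $u$ is admissible and $Du=F$. By Lemma~\ref{le:jump} the form $g=\jump u\in\Lp^{2}_{\tau}(\Sigma)$ satisfies $\dbb g=\jump F=f$.
\end{proof}

\begin{remark}
The operators $\dbb$ are closed, densely defined and form a complex. By Theorem~\ref{th:main-boundary} and the open mapping theorem, the solution of least norm satisfies $\norm{g}_{\Lp^{2}(\Sigma)}\leq C\norm{f}_{\Lp^{2}(\Sigma)}$. The usual theory of Hilbert complexes then shows that the Kohn Laplacian $\dbb\dbb^{*}+\dbb^{*}\dbb$ has closed range in every degree, and that it has a bounded inverse in the degrees $1\leq q\leq n-2$.
\end{remark}

\section{The annular case}

Now $\Omega$ is a hole in a larger domain. That $\Hs^{1}$ estimates on the hole lead to $\Lp^{2}$ estimates on the annulus was shown in \cite{CLS18}, see also \cite{ChHa21}. With Theorem~\ref{th:support} at hand the argument is short, so we include it.

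\begin{theorem}\label{th:annulus}
Let $\Omega$ be a bounded pseudoconvex Lipschitz domain, let $U\supseteq\cO$ be bounded, open and pseudoconvex, and let $\Xi=U\setminus\cO$. Then the maximal operator $\db$ in $\Lp^{2}(\Xi)$ has closed range in every degree. Every closed form in $\Lp^{2}(\Xi)$ of degree $q\geq1$, $q\neq n-1$, belongs to the range.
\end{theorem}

\begin{proof}
Let $f\in\Lp^{2}(\Xi)$ be closed of degree $q\geq1$, and let $f^{0}$ be its extension by zero to $U$. The distribution $w=\db f^{0}$ on $U$ is supported in $\cO$. So it is a closed element of $\Hs^{-1}_{\cO}$, and it depends continuously on $f$. We claim that $f$ is in the range if and only if $w$ satisfies the conditions of Theorem~\ref{th:support}. For $q=n$ we have $w=0$ and regard them as satisfied.

If $f=\db u$ with $u\in\Lp^{2}(\Xi)$, then $v=f^{0}-\db u^{0}$, as a distribution on $U$, is supported in $\cO$ and satisfies $\db v=w$. This is condition (a).

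Conversely, let $v\in\Hs^{-1}_{\cO}$ solve $\db v=w$. Then $Gv$ and $Gw$ belong to $\Lp^{2}(U)$, and \eqref{eq:G} gives $\db Gw=w$ and $\db Gv=v-Gw$. Thus $f^{0}-Gw$ is closed in $U$. By Theorem~\ref{th:hormander} it equals $\db u_{1}$ for some $u_{1}\in\Lp^{2}(U)$. Since $v$ vanishes on $\Xi$, we get $\db(u_{1}-Gv)=f$ there. This proves the claim.

Condition (b) is a closed condition on $f$, so the range is closed. For $q\leq n-2$ the closed form $w$ has degree at most $n-1$, and the condition holds automatically.
\end{proof}

\section{Conclusion}

On every bounded pseudoconvex Lipschitz domain we have obtained the decomposition $f=R\db f+\db Rf$, with one operator $R$ that is bounded in all Sobolev spaces. It extends the solvability theorem of \cite{Ko73} to Lipschitz boundaries. In a way that resembles \cite{SkPa23}, we combined it with its adjoint and with approximation along fixed directions in the charts. At the index $\frac12$ this gives the closed range of $\dbb$ without the plurisubharmonic defining function assumed in \cite{Sh03}. At the index $1$ it gives the closed range of $\db$ on annuli with any Lipschitz pseudoconvex hole. The proof depends on the cone condition \eqref{eq:cone} and on the weight $\abs{z}^{2}$. It therefore says nothing about H\"older boundaries, or about domains in manifolds that carry no strictly plurisubharmonic function near $\cO$.

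\end{document}
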